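# Finiteness of zero-cycles on homogeneous spaces over p-adic fields and number fields

Claude

*Autonomous unpublished manuscript*

## Introduction

For a smooth projective variety $X$, let $A_0(X)\subset CH_0(X)$ be the group of zero-cycles of degree zero modulo rational equivalence. It is conjectured that $A_0(X)$ is finite when $X$ is rationally connected over a $p$-adic field ([CT2], [KS], [CT3]). The same question is open over number fields. We settle both for homogeneous spaces with connected stabilizers.

**Theorem.** *Let $k$ be a $p$-adic field or a number field. Let $V$ be a homogeneous space of a connected linear $k$-group, with connected geometric stabilizers. If $X$ is a smooth projective variety birational to $V$, then $A_0(X)$ is finite.*

No rational point is assumed. The theorem covers all toric varieties, all connected linear groups and their torsors, and all projective homogeneous varieties.

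**Previous results.**

- Finiteness for geometrically rational surfaces is due to Bloch [Bl] for conic bundles and to Colliot-Thélène [CT1] in general. For tori of dimension at most 3 it follows from Merkurjev [Me].
- Over $p$-adic fields, Kollár and Szabó [KS] proved vanishing in the case of good, separably rationally connected reduction.
- For compactifications of connected linear groups over $p$-adic fields, Colliot-Thélène [CT3] proved that the *prime-to-$p$* part is finite. He identified wild ramification as the obstacle for the $p$-part. Saito and Sato [SS] extended prime-to-$p$ finiteness to rationally connected varieties (see also [CT4]).
- Vanishing is known for many projective homogeneous varieties [CM], [Kr]. C-Ramachandran and Hogadi [CH] treat Severi–Brauer flag varieties over local and global fields.

**What is new** is the $p$-primary part over $p$-adic fields and the whole statement over number fields. To my knowledge, both were open even for tori.

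**Method.** The starting point is the idea of [CH], which builds on [CM]. One compares closed points by changing their residue fields one prime-degree step at a time, passing through auxiliary fields supplied by class field theory. We use this strategy, though no result of [CH]. We replace their interpolation of minimal polynomials by a norm construction (Lemma 1), which lets us carry a torsor along as the field changes. Over a $p$-adic field this moves all closed points onto finitely many curves. An approximation lemma for rational equivalences (Lemma 6) then gives access to number fields.

We freely use class field theory, Tate–Nakayama theory and duality for tori [Mi], and the Galois cohomology of simply connected groups over local and number fields [PR]. All fields have characteristic zero.

## 1. Zero-cycles on gerbes

For a smooth integral variety $U$, let $U^c$ be a smooth projective compactification. The group $CH_0(U^c)$ is a stable birational invariant and is covariant in $U$. By the moving lemma [Le, I.II.3.5], it is the quotient of $Z_0(U)$ by the cycles
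$$\varphi_*\operatorname{div}f. \tag{1}$$
Here $\varphi:C\to U^c$ is a map from a smooth projective integral curve, $\varphi^{-1}(U)\ne\emptyset$, and $f$ is a unit outside $\varphi^{-1}(U)$.

If $U$ is geometrically unirational, $A_0(U^c)$ has finite exponent [CT3, Prop. 11]. It is then finite if and only if $CH_0(U^c)$ is finitely generated.

A *gerbe* will mean an algebraic $k$-stack $\mathcal H$ that is geometrically the classifying stack of a connected linear group. A *model* of $\mathcal H$ is a variety $U$ which is a $GL_n$-torsor over $\mathcal H$, such as the frame bundle of a faithful vector bundle. Put $CH_0(\mathcal H)=CH_0(U^c)$.

For $L/k$ finite, the lifts to $U(L)$ of a point $x\in\mathcal H(L)$ form one $GL_n(L)$-orbit. They therefore define a single class $[x]\in CH_0(\mathcal H)$. These classes generate, and $[x_{L'}]=[L':L][x]$.

A morphism $U'\to\mathcal H$ from a smooth integral variety induces a map $CH_0(U'^c)\to CH_0(\mathcal H)$ compatible with points, because $U'\times_{\mathcal H}U\to U'$ is Zariski locally trivial. Hence $CH_0(\mathcal H)$ is independent of the model and covariant in $\mathcal H$. Relations among classes $[x]$ proved over an intermediate field hold over $k$, by push-forward.

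### Toric gerbes

Gerbes banded by a torus $T$ are classified by $H^2(k,T)$. If $1\to R\to Q\to T\to1$ is exact and $H^3(k,R)=0$, every $T$-gerbe is induced by a $Q$-gerbe.

Let $Q=R_{E/k}\mathbb G_m$ with $E$ étale. A $Q$-gerbe $\mathcal Q$ corresponds to a class $B\in\operatorname{Br}E$. It has an $L$-point exactly when $B_{E\otimes L}=0$. The point is then unique up to isomorphism, and we write $[L]$ for its class.

**Lemma 1.** *Let $\ell$ be prime, $\mu_\ell\subset k$, and $a,b\in k^*\setminus k^{*\ell}$. Suppose $B=(a,\beta)_\ell$ with $\beta\in E^*$. Define an étale $k$-algebra $M$ by*
$$\operatorname{Spec}M=R_{E/k}\operatorname{Spec}E[y]/(y^\ell-\beta).$$
*If $b/a\in N_{M/k}M^*$, then $[k(\sqrt[\ell]a)]=[k(\sqrt[\ell]b)]$ in $CH_0(\mathcal Q)$.*

*Proof.* Write $b/a=N(z)$ and put $a(t)=a\,N(1-t+tz)$. Since $\beta$ is an $\ell$-th power in $E\otimes M$, the projection formula gives $(a(t),\beta)=B$ over $E(t)$. Thus $B$ vanishes generically, hence everywhere, on the smooth curve $y^\ell=a(t)\neq0$. This curve therefore maps to $\mathcal Q$. Compare its fibres at $t=0$ and $t=1$. ∎

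### Reductive gerbes

Dividing automorphism groups by their unipotent radicals gives $\mathcal H\to\mathcal H^{\rm red}$. This map is bijective on isomorphism classes over every field [Bo, §4]. So a dense open subset of a model of $\mathcal H^{\rm red}$ lifts to $\mathcal H$ and represents all its points. Thus $CH_0(\mathcal H)$ is a quotient of $CH_0(\mathcal H^{\rm red})$, and it suffices to prove finite generation for reductive gerbes.

Let $\mathcal H$ be reductive. Its band is represented by a quasi-split group $H$, and there is a morphism $\mathcal H\to BH^{\rm ad}$. Let $W$ be the Weyl group and $\mu$ the centre of $H^{\rm sc}$. A point $x\in\mathcal H(L)$ has a boundary class $c(x)\in H^2(L,\mu)$.

A maximal torus $T\subset H$ gives a $T$-gerbe
$$\mathcal T=\mathcal H\times_{BH^{\rm ad}}BT^{\rm ad}\longrightarrow\mathcal H .$$
If $L$ is $p$-adic or a totally imaginary number field, $H^1(L,H^{\rm ad})\to H^2(L,\mu)$ is injective. Therefore
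$$x\text{ lifts to }\mathcal T(L)\iff c(x)\mapsto0\text{ in }H^2(L,T^{\rm sc}). \tag{2}$$

Call $T$ *elliptic* if $T^{\rm sc}$ is anisotropic. Over a $p$-adic field this implies $H^2(L,T^{\rm sc})=0$. Over a number field, ellipticity at one place implies the Hasse principle for $H^2(L,T^{\rm sc})$ [PR, Prop. 6.12]. Finally, every Galois cocycle with values in $W$ is the type of a maximal torus of $H$ [Gi2].

## 2. From homogeneous spaces to gerbes

Call a connected linear group $G$ *quasi-trivial* if its reductive quotient is an extension of a quasi-trivial torus by a simply connected semisimple group. By the Levi decomposition and [CT3, Prop. 2], every connected linear group is a quotient of such a group by a torus. So in the Theorem we may assume that the acting group $G$ is quasi-trivial.

**Proposition 2.** *Let $G$ be quasi-trivial and $\mathcal H=[V/G]$. Suppose $k$ is $p$-adic, or $k$ is a number field and $\mathcal H$ has no real points. Then $CH_0(V^c)\cong CH_0(\mathcal H)$.*

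A field is *$\ell$-special* if its absolute Galois group is pro-$\ell$. We use three known facts.

**(a)** Over a $p$-adic or totally imaginary field $L$, one has $H^1(L,G)=1$ and $G(L)/R=1$ [CT3, proof of Thm. 3 and the following remark].

**(b)** If $\mathcal E$ is $\ell$-special of cohomological dimension at most 2, then $H^1(\mathcal E,G)=1$ for our group $G$. Indeed, Serre's Conjecture II is known in the following cases ([BP], [Gi1]; see [Gi3]):

- classical types, $G_2$ and $F_4$;
- trialitarian $D_4$, $E_6$, $E_7$ with Tits algebras of index at most $2,3,4$ respectively;
- $E_8$ over $\ell$-special fields.

The index bounds hold because $G$ comes from a field over which index equals exponent.

**(c)** Over an $\ell$-special field, let $\eta\ne0$ be a symbol in $K_3^M/\ell$ with $\eta\cdot\{f\}=0$. Then $f$ is a norm from a cyclic extension of degree $\ell$ that kills $\eta$ (Rost, Suslin–Joukhovitski [SJ]; see [Ma, §4] for this form).

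The tower in the next proof is a variant, for units, of a construction of Izquierdo and Lucchini Arteche [IL].

*Proof.* Let $U$ be a model of $\mathcal H$ and put $Y=V\times_{\mathcal H}U$. This is a $GL_n$-torsor over $V$ and a $G$-torsor over $U$. Extend $Y\to U$ to $Y^c\to U^c$. Shrink $U$ so that the fibres above it are smooth compactifications of the fibres of $Y$.

By (a), each closed fibre has $CH_0=\mathbb Z$, generated by a rational point. This defines a surjection $s:Z_0(U)\to CH_0(Y^c)$ lifting the map to $CH_0(U^c)$. We must show that $s$ kills each relation (1).

If $k$ is $p$-adic, descend the data to a countable subfield $k_0$ that is algebraically closed in $k$. It has the same absolute Galois group as $k$. Otherwise put $k_0=k$. The field $F=k_0(C)$ is countable and not formally real, and $\operatorname{cd}F\le3$. Call an element of a finite extension of $F$ a *unit* if it is a unit above $C\setminus\varphi^{-1}(U)$.

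Fix a prime $\ell$. We build finite extensions $F=E_0\subset E_1\subset\cdots$ and units $f_i\in E_i$, with $f_0=f$, such that the norm of $f_{i+1}$ is a prime-to-$\ell$ power of $f_i$. Two kinds of step are available.

1. Make an extension of degree prime to $\ell$, keeping $f_i$.
2. Kill a given symbol in $K_3^M(E_i)/\ell$.

For step 2, note that $K_4^M/\ell=0$. By (c), after a step of the first kind, either the symbol is zero or $f_i=N(y)$ in a cyclic extension of degree $\ell$ that kills it. At a place above $C\setminus\varphi^{-1}(U)$ that does not split in this extension, $y$ is a unit. At one that splits, the valuations of $y$ sum to zero. Multiplying $y$ by a suitable $\sigma(g)/g$ makes it a unit.

Enumerate the elements and the triples of nonzero elements of $\bar F$, each infinitely often. Adjoin each element whose degree over the current field is prime to $\ell$. Kill the symbol of each triple that lies in the current field. The union $\mathcal E$ is $\ell$-special and has $K_3^M(\mathcal E)/\ell=0$. So $\operatorname{cd}\mathcal E\le2$ by the norm residue theorem.

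By (b), the curve with function field $E_i$ lifts to $Y^c$ for large $i$. The divisor of $f_i$ lies over $U$, and it shows that $m\,s(\varphi_*\operatorname{div}f)=0$ for some $m$ prime to $\ell$. This holds for every $\ell$. ∎

## 3. The p-adic case

Let $k$ be $p$-adic. For smooth projective $X$ and $n$ prime to $p$, the group $CH_0(X)/n$ is finite. This is the theorem of Saito–Sato combined with Gabber's refined alterations ([SS], [CT4]). It remains to prove that $CH_0(\mathcal H)_{(p)}=CH_0(\mathcal H)\otimes\mathbb Z_{(p)}$ is finitely generated over $\mathbb Z_{(p)}$.

A *$p'$-extension* is a finite extension of degree prime to $p$. A *tower* is a succession of cyclic extensions of degree $p$. Sylow's theorem, applied in the Galois closure, gives:

**(S)** For every finite $L/k$ there is a $p'$-extension $k_1/k$ such that $Lk_1/L$ is a $p'$-extension and $Lk_1/k_1$ is a tower.

Let $K/k$ be a Galois splitting field of the torus or quasi-split group under study, with group $\Gamma$. Call $L/k$ *disjoint* if it is linearly disjoint from $K$.

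Along a $p'$-extension, restriction is injective and push-forward is surjective on $CH_0(\cdot)_{(p)}$. Disjoint fields of $p$-power degree remain disjoint fields after such a base change. So we may assume, when convenient, that $\Gamma$ is a $p$-group, that $\mu_p\subset k$, and that $[k:\mathbb Q_p]$ is as large as we please.

**Proposition 3 (change of field).** *Let $\mathcal T$ be a gerbe banded by a torus $T$ split by $K$. Let $L,L'$ be disjoint fields of the same degree $p^m$. For each $x\in\mathcal T(L)$ there is $x'\in\mathcal T(L')$ with $[x]=[x']$ in $CH_0(\mathcal T)_{(p)}$.*

*Proof.* Choose an exact sequence of tori
$$1\to R\to Q=R_{K/k}\mathbb G_m^r\to T\to1 .$$
As $H^3(k,R)=0$, some $Q$-gerbe $\mathcal Q$ induces $\mathcal T$. The obstruction to lifting $x$ to $\mathcal Q$ lies in $H^2(L,R)$. Twisting $\mathcal Q\to\mathcal T$ by a class in $H^2(k,R)$ changes the obstruction by the restriction of that class.

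By local duality, $H^2(k,R)$ is divisible, and corestriction from the disjoint field $L$ is bijective. So restriction is surjective, and we may assume that $x$ lifts.

Let $B=(B_j)\in(\operatorname{Br}K)^r$ be the class of $\mathcal Q$. It is split by $KL$, hence by $KL'$. It suffices to prove $[L]=[L']$ in $CH_0(\mathcal Q)_{(p)}$. After a $p'$-extension, $\Gamma$ is a $p$-group, $\mu_p\subset k$, both fields are towers, and $[k:\mathbb Q_p]\ge2|\Gamma|+r+2$. We induct on $m$.

*The case $m=1$.* Write $L=k(\sqrt[p]a)$ and $L'=k(\sqrt[p]b)$. Let $\Delta=\ker(k^*/p\to K^*/p)$, which has dimension at most $|\Gamma|$. By passing through a third field, we may assume that $a,b$ are independent modulo $\Delta$.

The Hilbert pairing on $k^*/p$ is perfect, and this space has dimension $[k:\mathbb Q_p]+2$. So we can choose $\gamma_1,\dots,\gamma_r\in\Delta^\perp$, independent modulo $\Delta$, with
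$$\operatorname{inv}_k(a,\gamma_j)=\operatorname{inv}_k(b,\gamma_j)=\operatorname{inv}_KB_j .$$
By duality, $\Delta^\perp$ is the image of the norm from $K$. Write $\gamma_j=N_{K/k}\beta_j$ in $k^*/p$. Then $B_j=(a,\beta_j)$.

The map $\mathbb F_p[\Gamma]^r\to K^*/p$ defined by the $\beta_j$ is injective on $\Gamma$-invariants, because the $\gamma_j$ are independent modulo $\Delta$. Since $\Gamma$ is a $p$-group, the map is injective.

Adjoining to $K$ the $p$-th roots of all conjugates of the $\beta_j$ therefore gives the Galois group $\mathbb F_p[\Gamma]^r\rtimes\Gamma$ over $k$. The algebra $M$ of Lemma 1 is the fixed field of $\Gamma$. Its maximal abelian subextension has group $(\mathbb F_p[\Gamma]^r)_\Gamma=\mathbb F_p^r$, so it is $k(\sqrt[p]{\gamma_1},\dots,\sqrt[p]{\gamma_r})$. By the norm limitation theorem, $b/a$ is a norm from $M$. Lemma 1 applies.

*The case $m>1$.* Let $k_1\subset L$ and $k_1'\subset L'$ be the first layers. As $k^*/p$ is large, there is a cyclic $k_2/k$ of degree $p$ such that $k_1k_2$ and $k_1'k_2$ are disjoint fields of degree $p^2$. Extend these to disjoint towers $M_1,M_2$ of degree $p^m$. Induction over $k_1$, $k_2$ and $k_1'$ in turn gives
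$$[L]=[M_1]=[M_2]=[L'].\qquad∎$$

This last step is the auxiliary-field argument of [CH].

**Proposition 4.** *For every toric gerbe $\mathcal T$, the module $CH_0(\mathcal T)_{(p)}$ is finitely generated.*

*Proof.* We induct on $n=|\Gamma|$. After a $p'$-extension, $n$ and the order of the class of $\mathcal T$ are powers of $p$, and disjoint fields of every $p$-power degree exist. A field that is not disjoint contains a subfield of $K$ larger than $k$. By induction, points over such fields span a finitely generated module.

*Reduction to one field in each degree.* Choose any disjoint field $L_m$ of degree $p^m$. Let $x\in\mathcal T(L)$, with $L$ disjoint and $v_p[L:k]=m$. By (S) and Proposition 3, $[x]$ is a unit multiple of the class of a point over $L_mk_1$, for some $p'$-extension $k_1/k$.

That point descends to $L_m$. Indeed, restriction along a $p'$-extension is injective on $p$-primary cohomology. So $\mathcal T(L_m)\neq\emptyset$, and $H^1(L_m,T)\to H^1(L_mk_1,T)$ is an injection. Both groups are isomorphic to $\hat H^{-1}(\Gamma,X_*(T))$, so it is a bijection.

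Each $\mathcal T(L_m)$ is finite up to isomorphism. It therefore suffices to treat one field $L_m$ for each large $m$.

A disjoint field $k_2$ of sufficiently large $p$-power degree neutralizes $\mathcal T$, since corestriction is injective on $H^2$. Choosing $L_m\supset k_2$ and replacing $k$ by $k_2$, we reduce to $\mathcal T=BT$. We now choose the fields $L_m$ afresh.

*One curve for all degrees.* Let $e$ be the ramification index of $K/k$, let $\pi$ be a uniformizer of $k$, and let $\chi$ be an unramified character of order $n$. Then $\chi_K$ defines the unramified extension $K'/K$ of degree $e$. Choose $\omega\in\mathcal O_{K'}$ of trace 1. Since $e$ is a power of $p$, there is a uniformizer $\varpi$ of $K$ with $\varpi^e/\pi\equiv1\pmod\varpi$.

Let $C$ be the $k$-scheme whose $F$-points are the pairs $(u,y)\in F\times(K\otimes F)$ such that $t:=u^e/\pi-1$ is invertible and
$$t=(u/\varpi-1)^e\,N_{K'/K}(1+\omega y).$$
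It is quasi-finite over the $u$-line. At every point over a field $F$, the class $(\chi,t)\in\operatorname{Br}F$ is split by $K\otimes F$.

For $p^m>e$, define $L_m=k(t)$ by the Eisenstein equation
$$t^{p^m}=\pi(1+t),$$
and put $u=t^{p^m/e}$. In each factor of $K\otimes L_m$,
$$(u/\varpi-1)^e\equiv(u/\varpi)^e-1\equiv t\pmod\varpi ,$$
and $t$ has smaller valuation than $\varpi$. So $t/(u/\varpi-1)^e$ is a principal unit, and Hensel's lemma supplies $y$. We obtain a closed point $P_m\in C$ with residue field $L_m$.

Since $t$ is a uniformizer of $L_m$, the class $(\chi,t)$ has order $n$. Hence $L_m$ is disjoint, and $(\chi,t)$ generates
$$\operatorname{Br}(KL_m/L_m)=H^1(L_m,T_1),\qquad T_1=R_{K/k}\mathbb G_m/\mathbb G_m .$$

Choose finitely many representatives $\lambda\in X_*(T)$ for the elements of $\hat H^{-1}(\Gamma,X_*(T))$. Each defines a homomorphism $T_1\to T$, given on cocharacters by $1\mapsto\lambda$. By functoriality of the Tate–Nakayama isomorphism, the images of $(\chi,t)$ exhaust $H^1(L_m,T)$.

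Thus, for large $m$, every point of $BT(L_m)$ is the value at $P_m$ of one of finitely many rational maps $C_{\rm red}\dashrightarrow BT$. Their classes lie in the images of the Picard groups of finitely many smooth projective curves. These images are finitely generated, because such Picard groups are finite modulo every positive integer and $A_0(BT)$ has finite exponent. ∎

**Proposition 5.** *For every gerbe $\mathcal H$ over a $p$-adic field, $CH_0(\mathcal H)$ is finitely generated.*

*Proof.* We take $\mathcal H$ reductive and work in $CH_0(\mathcal H)_{(p)}$. We may assume that $\Gamma$ is a $p$-group and $[k:\mathbb Q_p]\ge|\Gamma|+3$. By induction on $|\Gamma|$, only points over disjoint fields need be considered.

The characters $\operatorname{Gal}(\bar k/k)\to\mathbb Z_p$ form a free module of rank $[k:\mathbb Q_p]+1$. Call a family of characters *independent* if their reductions modulo $p$ are linearly independent modulo $\operatorname{Hom}(\Gamma,\mathbb Z/p)$. An independent character $\kappa$ defines a $\mathbb Z_p$-extension $k_\kappa$, with layers $k_{\kappa,m}$.

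*Tori attached to characters.* Combining $\kappa$ with the prime-to-$p$ unramified character gives a surjection $\operatorname{Gal}(\bar k/k)\to\Gamma\times\hat{\mathbb Z}$. Send $1\in\hat{\mathbb Z}$ to a Coxeter element $w$ of the relative Weyl group $W^\Gamma$. This cocycle defines an elliptic maximal torus $T_\kappa$, with gerbe $\mathcal T_\kappa$.

Suppose $L$ is linearly disjoint from $Kk_\kappa$, and let $x\in\mathcal H(L)$. The Galois group of $L$ has image $\Gamma\times d\hat{\mathbb Z}$, with $d$ prime to $p$ and dividing $[L:k]$. We claim:

**(L)** The point $x$ lifts to $\mathcal T_\kappa$ over a $p'$-extension of $L$. It lifts over $L$ itself if $[L:k]$ is a power of $p$.

In the second case $d=1$, so $T_\kappa$ remains elliptic. In general, let $\lambda$ be a character of $T_\kappa^{\rm sc}$ defined over $L$. Then $\sum_{i<d}w^i\lambda$ is defined over $k$, hence is zero. Since $W$ acts trivially on $\mu$, we get $d\lambda|_\mu=0$. By duality, $d$ kills the map $H^2(L,\mu)\to H^2(L,T_\kappa^{\rm sc})$. So the $p$-part of $c(x)$ maps to zero. The remaining part dies in an unramified $p'$-extension. Now (2) gives (L).

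*Change of field.* Let $\psi$ be independent, let $L/k$ be a disjoint tower of degree $p^m$, and let $x\in\mathcal H(L)$. We show by induction on $m$ that $[x]$ is the class of a point over $k_{\psi,m}$.

Let $k_1$ be the first layer of $L$, with character $\phi$. Choose $\psi',\kappa$ whose reductions are linearly independent modulo the span of $\phi$, $\psi \bmod p$ and $\operatorname{Hom}(\Gamma,\mathbb Z/p)$. By induction over $k_1$, we may replace $L$ by $k_1k_{\psi',m-1}$.

Both this field and $k_{\psi,m}$ are abelian $p$-extensions. Comparing characters of order $p$ shows that each is linearly disjoint from the $(\Gamma\times\hat{\mathbb Z})$-extension splitting $T_\kappa$. Lift $x$ by (L), and apply Proposition 3 to $\mathcal T_\kappa$.

*Conclusion.* Fix an independent pair $\psi,\kappa$. By (S) and the last step, the class of any point over a disjoint field is a unit multiple of the class of a point over some $k_1k_{\psi,m}$, with $k_1/k$ a $p'$-extension. By (L), it lies in the image of $CH_0(\mathcal T_\kappa)_{(p)}$. Apply Proposition 4. ∎

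Propositions 2 and 5 prove the Theorem over $p$-adic fields.

## 4. Approximation

From now on $k$ is a number field. Fix a finite set of places $\Sigma$ and a finite Galois extension $k'/k$.

Call a finite étale $k_v$-scheme *admissible* if all its residue fields contain a copy of $k'$. Call a finite extension $L/k$ *admissible* if $L\otimes k_v$ is admissible for all $v\in\Sigma$. Let $CH_0(X)^{\rm adm}$ be the sum of the images of $CH_0(X_L)$ over all admissible $L$.

**Lemma 6.** *Let $X$ be smooth, projective and geometrically integral. If $z\in CH_0(X)$ vanishes over $k_v$ for all $v\in\Sigma$, then $z\in CH_0(X)^{\rm adm}$.*

*Proof.* Put $N=[k':k]$. We use the following observation twice.

**(N)** Let $Y$ be a reduced projective $k_v$-curve. The norm to $Y$ of a general section of a very ample bundle on $Y\otimes_kk'$ has an étale, admissible zero scheme, which avoids any given finite set.

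Indeed, geometrically the norm is a product of $N$ independent general sections. So the zero scheme of the section maps isomorphically onto that of its norm.

*Step 1: a global support.* Represent $z$ by a cycle. The algebraic closure of $k$ in $k_v$ is existentially closed in $k_v$, so $z$ is already rationally trivial over it. Write $z_{k_v}=\varphi_{v*}\operatorname{div}f_v$ on a smooth projective curve, possibly disconnected, with all data algebraic over $k$.

Each point $c$ of $\operatorname{div}f_v$, of multiplicity $n_c$, is then a completion of a point $\operatorname{Spec}L_c\to X$, with $L_c$ a number field. Let $D$ be the disjoint union of the support of $z$ and two copies of each $\operatorname{Spec}L_c$. Give these copies multiplicities $n_c$ and $-n_c$. Together with $z$, this defines a cycle $\tilde z$ on $D$ that pushes forward to $z$.

Over $k_v$, part of $\tilde z$ is $\operatorname{div}f_v$, and the rest pushes forward to the zero cycle. Group the remaining points by their image $q\in X_{k_v}$. Embed each group in a projective line over $k_v(q)$ that maps constantly to $q$. We obtain a smooth projective curve $C_v\supset D_{k_v}$, mapping to $X$, on which $\tilde z$ is principal.

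*Step 2: a nodal complete intersection.* Fix an embedding $D\subset\mathbb P^1\subset\mathbb P^m$ over $k$, with $m$ large. Extend it to embeddings $C_v\subset\mathbb P^m$, using line bundles of large degree congruent to $K_{C_v}-\varphi_v^*K_X$ modulo $N\operatorname{Pic}C_v$. Thus $C_v\subset X'_{k_v}$, where $X'=X\times\mathbb P^m$.

Let $h$ be the sum of the hyperplane class of $\mathbb P^m$ and $N$ times a very ample class on $X$. By [AK], $C_v$ lies on a smooth complete intersection surface $Z_v$, cut out by sections of classes $a_ih$ with the $a_i$ independent of $v$. Adjunction gives
$$(dh-C_v)|_{C_v}\equiv\Big(d+\sum a_i-m-2\Big)h|_{C_v}\pmod{N\operatorname{Pic}C_v}.$$

Choose $d$ large, with this coefficient divisible by $N$. By (N), the class on the left contains an admissible étale divisor $B_v$ disjoint from $D$. By Serre vanishing and Bertini, some smooth $C_v'\in|dh-C_v|$ on $Z_v$ meets $C_v$ exactly in $B_v$. Then $Y_v=C_v\cup C_v'$ is a nodal complete intersection in $X'_{k_v}$.

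The bundle $\mathcal O(\tilde z)$ on $Y_v$ is trivial on $C_v$ and on $C_v'$. It is therefore given by a gluing unit on $B_v$. As $B_v$ is admissible, this unit is a norm from $B_v\otimes_k k'$. So $\mathcal O(\tilde z)$ is the norm of a line bundle on $Y_v\otimes_k k'$.

For $j$ large, $\mathcal L=\mathcal O(\tilde z+Njh)$ has $H^1(Y_v,\mathcal L)=0$. By (N), it has a section $s_v$ with admissible étale zero scheme.

*Step 3: approximation.* Tuples of equations of the chosen degrees that vanish on $D$ form an affine space over $k$. Consider the open subset where they define a curve $Y$, smooth along $D$, with $H^1(Y,\mathcal L)=0$. The pairs $(Y,s)$ with $s\in H^0(Y,\mathcal L)$ form a vector bundle over it. This variety is rational, so we can approximate all the $(Y_v,s_v)$ by one pair $(Y,s)$ over $k$.

By Krasner's lemma, the points of $\operatorname{div}s$ have admissible residue fields. Moreover $\tilde z\sim\operatorname{div}s-Nj\,(h\cdot Y)$, and every multiple of $N$ comes from $k'$. Project to $X$. ∎

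For geometrically unirational $X$, the group $A_0$ is zero over $\mathbb C$ and finite over $\mathbb R$ [CI]. Lemma 6 and §3 therefore give the following, for $X$ as in the Theorem or a compactified model of a gerbe:

**(A)** If $CH_0(X)^{\rm adm}$ is finitely generated for one pair $(\Sigma,k')$, then so is $CH_0(X)$.

**Lemma 7.** *Let $x_i\in\mathcal H(L_i)$ be finitely many points over admissible fields, and let $K_1/k$ be finite. There are a smooth projective curve $C$, a dense open subset $C^0$ mapping to $\mathcal H$, and a finite map $f:C\to\mathbb P^1$ with these properties.*

1. *The fibre $f^{-1}(0)\subset C^0$ is étale. It consists of the $x_i$ and of points whose fields contain $k'$.*
2. *There are $u\in k$, arbitrarily close to $0$ at $\Sigma$, such that $f^{-1}(u)=\operatorname{Spec}L\subset C^0$, where $L$ is an admissible field whose Galois closure is linearly disjoint from $K_1$.*

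*Moreover, points over such fields $L$ generate $CH_0(\mathcal H)^{\rm adm}$.*

*Proof.* Lift the $x_i$ to distinct closed points of a model, with residue fields $L_i$. Choose a smooth geometrically integral curve through them. Add a reduced divisor $D_1$ of large degree that is a norm from $k'$.

A general pencil through the resulting very ample divisor has simple branching. Its geometric monodromy is thus the full symmetric group. Hilbert irreducibility with weak approximation, together with Krasner's lemma, gives property 2. For the last assertion, apply the same argument to $D_1$ alone and subtract. ∎

## 5. The number field case

### Quasi-trivial gerbes

Let $\mathcal Q$ correspond to $B\in\operatorname{Br}E$, where $E$ is split by a Galois extension $K/k$ with group $\Gamma$. The first lemma deals with real places.

**Lemma 8.** *Suppose $B$ is trivial at all finite places. Let $a,b\in k^*$ be totally negative nonsquares, with $k(\sqrt a,\sqrt b)$ linearly disjoint from $K$. Then $[k(\sqrt a)]=[k(\sqrt b)]$ in $CH_0(\mathcal Q)$.*

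*Proof.* Put $I=\operatorname{Hom}_k(E,K)$ and $A=\mathbb F_2^I$, with basis $(e_i)$. We impose local conditions, modulo squares, on an element $\beta\in E^*$.

- At real places, $\beta$ is negative exactly where $B\ne0$.
- Above the finite places that divide 2, ramify in $K$, or at which $a$ or $b$ is not a unit, $\beta$ is a square.
- For each $i\in I$ and each $g\in\Gamma$ fixing $i$, choose a new place with Frobenius $g$. Above it, $\beta$ is a uniformizer at the place given by $i$ and a square at the others.
- For each pair $i\ne j$, choose a new place split in $K$. Above it, $\beta$ is a uniformizer at $i$, a nonsquare unit at $j$, and a square elsewhere.

By linear disjointness, we can choose the new places so that $a$ and $b$ are squares there.

By Dirichlet's theorem, there is such a $\beta$ that is a unit at all remaining places except one in each factor of $E$, where it is a uniformizer. We can take these exceptional places of degree one, above distinct places of $k$. Reciprocity gives $(a,\beta)=B=(b,\beta)$. It also forces $a$ and $b$ to be squares at the exceptional places.

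The element $b/a$ is everywhere a local norm from the algebra $M$ of Lemma 1. At real places it is positive. At the places of the second condition, $M$ has a factor of degree one. At the new and exceptional places it is the square of a unit, and the ramification index is 2. Elsewhere it is a unit and $M$ is unramified. It remains to prove the Hasse norm principle for $M$.

The Galois group $\tilde\Gamma$ of $K(\sqrt{i(\beta)}:i\in I)$ over $k$ embeds in $A\rtimes\Gamma$. The inertia groups give all the $e_i$, so $\tilde\Gamma=A\rtimes\Gamma$, and $M$ is the fixed field of $\Gamma$.

The obstruction to the norm principle is dual to the subgroup of $H^2(\tilde\Gamma,\mathbb Z[\tilde\Gamma/\Gamma]/\mathbb Z)$ that vanishes on all decomposition groups. Since $\Gamma$ is a retract of $\tilde\Gamma$, this $H^2$ injects into
$$\ker\big(H^3(\tilde\Gamma,\mathbb Z)\to H^3(\Gamma,\mathbb Z)\big).$$
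So it suffices that $H_2(\tilde\Gamma,\mathbb Z)$ be generated by the homology of $\Gamma$ and of the decomposition groups.

In the Hochschild–Serre filtration, the graded pieces of $H_2(\tilde\Gamma,\mathbb Z)$ are $H_2(\Gamma,\mathbb Z)$ and quotients of $H_1(\Gamma,A)$ and $\Lambda^2A$. By Shapiro's lemma, $H_1(\Gamma,A)$ is generated by the classes $g\otimes e_i$ with $gi=i$. These come from the decomposition groups $\langle g\rangle\times\langle e_i\rangle$ of the third condition. The classes $e_i\wedge e_j$ come from the decomposition groups of the fourth. Lemma 1 now applies. ∎

**Lemma 9.** *For $\Sigma$ and $k'$ large enough, admissible fields split $B$, and there is a finite extension $K_1/k$ with the following property. The classes $[L]$, for $L$ admissible with Galois closure linearly disjoint from $K_1$, lie in one cyclic subgroup of $CH_0(\mathcal Q)$.*

*Proof.* Let $N$ kill $A_0(\mathcal Q)$, and put $n=[K:k]\operatorname{ord}(B)$. Let $\Sigma$ contain the archimedean places, a finite place, and all places below the support of $B$. Let $k'$ be totally imaginary, with local degrees divisible by $2Nn$ at the finite places of $\Sigma$. Then admissible fields split $B$.

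Put $K_1=K(\sqrt b)$, where $b\in k^*$ is totally negative and not a square in $K$. Choose a decomposition $CH_0(\mathcal Q)=\mathbb Z\zeta\oplus A_0(\mathcal Q)$. For each prime $\ell$, we show that the $\ell$-primary component of $[L]$ in $A_0(\mathcal Q)$ is zero.

Apply (S) for $\ell$, inside the Galois closure of $L$. We get $L_1/L$ of degree prime to $\ell$, and a subfield $L_2$ such that $L_1/L_2$ is a tower of degree $\ell^s$, the $\ell$-part of $2N$. The local degrees of $L_2/k$ at the finite places of $\Sigma$ are divisible by $n$. So $B_{E\otimes L_2}$ is trivial at all finite places.

If $L_2$ is totally imaginary, then $[L_1]=\ell^s[L_2]$ and we are done.

Otherwise $\ell=2$. Let $F(\sqrt a)/F$ be the step of the tower at which the field becomes totally imaginary. Lemma 8 over $F$ gives $[F(\sqrt a)]=[F(\sqrt b)]$. Hence $[L_1]=2^{s-1}[L_2(\sqrt b)]$, and $2^{s-1}$ is the 2-part of $N$. ∎

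### Toric gerbes

**Proposition 10.** *For every toric gerbe $\mathcal T$ over a number field, $CH_0(\mathcal T)$ is finitely generated.*

*Proof.* Let $K/k$, with group $\Gamma$, split the band $T$. By [CS, Lemma 0.6] there is an exact sequence of tori split by $K$,
$$1\to T\to S\to P\to1, \tag{3}$$
with $S$ flasque and $P$ quasi-trivial. We use two properties of flasque tori [CS]. First, $H^1(F,S)=0$ if $S_F$ has a cyclic splitting field. Second, $S$-torsors extend from dense open subsets of smooth varieties.

The gerbe $\mathcal T$ is a $P$-torsor over the induced $S$-gerbe $\mathcal S$. So they have stably birational models, and we may work with $\mathcal S$.

Choose $1\to R\to Q\to S\to1$, split by $K$, with $Q$ quasi-trivial and $X_*(Q)\to X_*(S)$ surjective on the invariants of every subgroup of $\Gamma$. Then $X_*(R)$ has trivial $H^1$ on every subgroup. By periodicity,
$$H^3(k,R)=\bigoplus_{v\text{ real}}H^3(k_v,R)=0 .$$
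So there is a $Q$-gerbe $\mathcal Q$ inducing $\mathcal S$.

Choose $\Sigma,k',K_1$ as in Lemma 9, with $K\subset k'$ and $K/k$ unramified outside $\Sigma$. For $L$ admissible, let $y_L\in\mathcal S(L)$ be the image of the point of $\mathcal Q(L)$. For $x\in\mathcal S(L)$, consider the $S$-torsor $\tau=\operatorname{Isom}(y_L,x)$. It has adelic points, because $KL/L$ is everywhere unramified.

*A finite invariant.* Let $\mathbf C_K$ be the idele class group of $K$. Let $\Lambda$ be the quotient of the finite group
$$\hat H^0(\Gamma,X_*(S)\otimes\mathbf C_K)\cong\hat H^{-2}(\Gamma,X_*(S))$$
by the images of the groups $S(k_v)$ with $v\notin\Sigma$.

Choose $t\in\tau(\mathbb A_L)$ and $t'\in\tau(K\otimes L)$. Let $\iota(x)\in\Lambda$ be the class of $N_{L/k}(t/t')$. It does not depend on $t'$. It does not depend on $t$ either, since at places of $\Sigma$ norms from $L$ are norms from $K$. Extend $\iota$ additively to formal sums of points over admissible fields.

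*If $L$ is linearly disjoint from $K$ and $\iota(x)=0$, then $x\cong y_L$.* The norm $\mathbf C_{KL}\to\mathbf C_K$ preserves fundamental classes. By Tate–Nakayama, it induces an isomorphism on $\hat H^0(\Gamma,X_*(S)\otimes-)$.

Consider the subgroup generated by all the $S(L_w)$ on one side, and by the $S(k_v)$ with $v\notin\Sigma$ on the other. By Chebotarev, both are the sum of the corestrictions of $\hat H^{-2}$ from the cyclic subgroups of $\Gamma$. So they correspond.

We can therefore change $t$ so that $t/t'$ has trivial class. Changing $t$ again by a norm from $S(\mathbb A_{KL})$, we get $t/t'\in S(KL)$. Then $t\in\tau(\mathbb A_L)\cap\tau(KL)=\tau(L)$, as claimed.

*The invariant is constant under small moves.* Let $\sum x_i$ be an effective sum with $\iota(\sum x_i)=0$. Apply Lemma 7 to the points $(x_i,y_{L_i})$ of $\mathcal S\times\mathcal Q$. The added points have fields containing $k'$, over which $S$ is split. So they have $\iota=0$, and their classes are multiples of $[y_{k'}]$.

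The difference of the two maps $C^0\to\mathcal S$ is an $S$-torsor, which extends to $C$. Its norm along $f$ is an $S$-torsor on $\mathbb P^1$. Over $\mathbb A^1$ this torsor is constant, say equal to $\tau_0$.

The invariant of the fibre at $u$ is computed from an adelic point $N(t_u)$ of $\tau_0$. It depends only on the components at $v\in\Sigma$, modulo the open subgroups of norms from $S(K\otimes k_v)$. By the implicit function theorem, these components can be chosen continuously in $u$ near $0$. So the invariant vanishes for $u$ close to $0$ at $\Sigma$.

For $u$ as in Lemma 7, the fibre is then the single point $y_L$. By Lemma 9, $\sum[x_i]$ lies in the subgroup generated by $[y_{k'}]$ and the image of $\zeta$.

Finally, $\ker\iota$ has finite index in the group of formal sums, so it is generated by its effective elements. Thus $CH_0(\mathcal S)^{\rm adm}$ is finitely generated. Apply (A). ∎

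### General gerbes

**Proposition 11.** *For every gerbe $\mathcal H$ over a number field, $CH_0(\mathcal H)$ is finitely generated.*

*Proof.* Take $\mathcal H$ reductive. Let $K/k$, with group $\Gamma$, be the minimal splitting field of $H$. Every coset of $W$ in $W\rtimes\Gamma$ contains an *elliptic* element, meaning one with no nonzero fixed vector in the root space [Sp, §7].

The variety of maximal tori is rational. By weak approximation, we can therefore choose maximal tori with prescribed unramified types at finitely many places unramified in $K$. If these types meet every conjugacy class, the splitting group is all of $W\rtimes\Gamma$. Fix such a torus $T$ over $k$, with splitting field $K_T$ and gerbe $\mathcal T$.

The fibre $\mathcal Z$ of $\mathcal H\to BH^{\rm ad}$ is banded by the centre of $H$. It is neutral at almost all places. Its points have $c=0$, and they lift to the gerbe of any maximal torus.

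Choose $\Sigma,k'$ so that every admissible $L$ is totally imaginary, has $KL/L$ unramified, and has $\mathcal Z(L_w)\ne\emptyset$ for all $w$. By (A), Lemma 7 and Proposition 10, it suffices to prove the following statement.

*If $L$ is admissible and linearly disjoint from $K_T$, and $x\in\mathcal H(L)$, then $[x]$ comes from $CH_0(\mathcal T)$.*

Let $\Pi$ be the finite set of places $w$ with $c(x)_w\ne0$. For each $\gamma\in W\rtimes\Gamma$, choose a new place $w_\gamma\notin\Pi$ whose Frobenius in $K_TL/L$ is an elliptic element of $W\gamma$. Thus $T$ is elliptic at every $w_\gamma$.

Choose a maximal torus $T'\subset H_L$ that is unramified and elliptic at $\Pi$, and unramified of type $\gamma$ at each $w_\gamma$. Its splitting field $K'/L$ has group $W\rtimes\Gamma$. It is elliptic at some place, so by (2) the point $x$ lifts to some $x'\in\mathcal T'(L)$.

Take a sequence (3) for $T'$, with $P=\prod R_{E_j/L}\mathbb G_m$ and $E_j\subset K'$. Let $\delta$ be its boundary map. For $w\in\Pi$, the map $\delta:P(L_w)\to H^1(L_w,T')$ is onto, since $T'$ is unramified at $w$. Choose $q_w\in P(L_w)$ such that the twist $\delta(q_w)x'$ comes from $\mathcal Z(L_w)$. Put $q_w=1$ at all other places.

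Let $\Omega$ consist of the $w_\gamma$ and of the places outside $\Pi$ that split completely in $K'$. We claim that $P(\mathbb A_L)$ is generated by $P(L)$, the groups $P(L_w)$ with $w\in\Omega$, and the open subgroup $\ker\delta$.

The quotient by these subgroups is discrete of finite exponent. A character of it gives cyclic extensions $E_j'/E_j$ in which all places above $\Omega$ split. The completely split places force $E_j'\subset K'$, by Chebotarev. Every element of $\operatorname{Gal}(K'/E_j)$ is a Frobenius above some $w_\gamma$, so it fixes $E_j'$. Hence $E'_j=E_j$, which proves the claim.

So there is $q\in P(L)$ with $\delta(q)_w=\delta(q_w)$ for all $w\notin\Omega$. Put $x''=\delta(q)x'$. Since $P$ is rational, $[x'']=[x']$.

At completely split places $\delta$ is zero. Thus $c(x'')$ is locally trivial except possibly at the $w_\gamma$, where $T$ is elliptic. By (2) and the Hasse principle for $H^2(L,T^{\rm sc})$, the image of $x''$ in $\mathcal H(L)$ lifts to $\mathcal T(L)$. ∎

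### End of the proof of the Theorem

Let $k$ be a number field, and let $G$ be quasi-trivial. Let $Y_0$ be the conic of the quaternion algebra $\mathbb H=(-1,-1)$. The variety $V\times Y_0$ is homogeneous under the quasi-trivial group $G\times GL_1(\mathbb H)$, with connected stabilizers. Its gerbe has no real points, by Hilbert's Theorem 90. By Propositions 2 and 11, $CH_0(X\times Y_0)$ is finitely generated.

Let $\Sigma$ be the set of places above $2$ and $\infty$, and let $k'=k(\sqrt{-1})$. Every admissible field splits $\mathbb H$. So $CH_0(X)^{\rm adm}$ lies in the image of $CH_0(X\times Y_0)$. By (A), $CH_0(X)$ is finitely generated, and therefore $A_0(X)$ is finite. ∎
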